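# Negatively curved Kähler metrics on hypersurfaces and on complete intersections of optimal codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every polarized projective manifold of dimension $n\ge2$ contains, in every large degree, a smooth hypersurface carrying a Kähler metric of negative holomorphic sectional curvature. If $n\ge 2d$, it also contains, in every large degree, a $d$-dimensional complete intersection carrying a Kähler metric of negative holomorphic bisectional curvature. Both ranges are optimal. The previously known ranges, due to Mohsen, were $n\ge3d$ and $n\ge4d-1$. The proof uses Auroux's estimated transversality for jets of high order.

## 1. Introduction

Negative holomorphic sectional curvature is the classical sufficient condition for a compact complex manifold to be Kobayashi hyperbolic. Negative bisectional curvature is the classical sufficient condition for its cotangent bundle to be ample.

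For complete intersections, both consequences are known. General hypersurfaces of high degree in $\mathbb P^n$ are hyperbolic (Siu [Si], Brotbek [Br]). General complete intersections of high degree and dimension $d\le n/2$ have ample cotangent bundle, as conjectured by Debarre [Deb] and proved by Brotbek–Darondeau [BD] and Xie [Xi].

These theorems do not produce metrics, and the metric conditions are stronger. Demailly [Dem] constructed hyperbolic surfaces with no Hermitian metric of negative holomorphic sectional curvature. Du and Xie [DX] showed that an ample vector bundle need not be Griffiths positive; see also their question on cotangent bundles in [DX, §5]. This leaves the question of whether negatively curved metrics exist in the same ranges of dimension.

**Previous results.** The best result is due to Mohsen [Mo], who introduced the Donaldson–Auroux method into this subject. In any projective $n$-fold he constructed $d$-dimensional complete intersections whose induced metric has

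- negative holomorphic sectional curvature if $n\ge 3d$;
- negative bisectional curvature if $n\ge 4d-1$.

Ancona and Gayet [AG] showed that, for $n\ge3d-1$, the bisectional curvature of a random complete intersection is negative on a set whose expected volume fraction tends to one. Broder and Gaussier [BG] constructed non-Kähler metrics of negative holomorphic sectional curvature on certain fibred surfaces with $c_1^2<c_2$. To my knowledge, no smooth hypersurface of dimension at least two in projective space was known to carry even a Hermitian metric of negative holomorphic sectional curvature.

**New results.** Let $L$ be an ample line bundle on a projective manifold $M$ of dimension $n$. A *complete intersection of dimension $d$ and degree $k$* is the zero set of a holomorphic section of $(L^k)^{\oplus(n-d)}$ that is transverse to zero.

**Theorem 1.1.** *Let $1\le d<n$. The following hold for every sufficiently large $k$.*

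**(S)** *There are a complete intersection $X\subset M$ of dimension $d$ and degree $k$, and a Kähler form $h\in2\pi c_1(L)$ on $M$, such that $h|_X$ has negative holomorphic sectional curvature.*

**(B)** *If $n\ge2d$, then $X$ and $h$ can be chosen so that $h|_X$ has negative holomorphic bisectional curvature.*

**Corollary 1.2.**

1. *Let $d\ge2$ and let $k$ be large. The smooth hypersurfaces of degree $k$ in $\mathbb P^{d+1}$ that carry a Kähler metric of negative holomorphic sectional curvature contain a nonempty Euclidean open set of the parameter space. These manifolds are simply connected, have no nonzero symmetric differentials of positive degree, and carry no Hermitian metric of nonpositive bisectional curvature.*
2. *For $d\ge 1$, the space $\mathbb P^n$ contains a compact $d$-dimensional complex submanifold admitting a Kähler metric of negative bisectional curvature if and only if $n\ge2d$.*

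For surfaces, the ambient spaces $\mathbb P^6$ and $\mathbb P^7$ of [Mo] are thus replaced by $\mathbb P^3$ and $\mathbb P^4$. The theorem is an existence statement. It gives no effective bound on $k$ and makes no claim about a Zariski-general complete intersection.

**The method.** The key idea of Auroux [Au], building on Donaldson [Do], is that the $r$-jet of a section of $L^k$ can be made transverse to a stratification of the jet space, with estimates that are uniform at the scale $k^{-1/2}$. In particular, the jet can be kept a definite distance away from any stratum of codimension greater than $n$.

Mohsen applies this to 2-jets, in order to exclude all null pairs of the second fundamental form. That is impossible in our range. For example, a hypersurface of dimension at least two has a null direction at every point, so the induced Fubini–Study metric never works. We construct the metric together with the submanifold, in three steps.

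1. We allow null pairs, but use jets of order $4n$ to exclude *curves directed by* null pairs of a special kind (§§3 and 5).
2. The absence of such curves lets us correct the Kähler potential on those pairs (§4). As a result, it suffices for the ambient curvature to be negative in $d-1$ directions, up to a universal error (§6).
3. A negatively curved complete intersection of dimension $d-1$ produces such an ambient metric (§7). The theorem follows by induction on $d$.

The duality argument in §4 is in the spirit of Sullivan [Su] and Harvey–Lawson [HL]. The radial potentials in §7 are a variant of Calabi's ansatz [Ca].

## 2. Conventions

Tangent vectors have type $(1,0)$. A Kähler form $h=i\partial\bar\partial H$ is identified with the Hermitian metric $|v|_h^2=\sum H_{j\bar l}v_j\bar v_l$. For a smooth real function $\varphi$ on an open subset of $\mathbb C^n$, put
$$Q\varphi(z;u,v)=\partial_u\partial_v\partial_{\bar u}\partial_{\bar v}\varphi(z).$$

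Write $N_h(u,v)=-R_h(u,\bar u,v,\bar v)$. If $\Gamma$ denotes the Christoffel symbols, the usual formula for the curvature reads
$$N_h(u,v)=QH(u,v)-|\Gamma(u,v)|_h^2. \tag{2.1}$$

Let $\gamma:(\mathbb C^2,0)\to M$ be a holomorphic germ with $\partial_1\gamma(0)=u$ and $\partial_2\gamma(0)=v$. Its covariant mixed derivative $\xi=\partial_1\partial_2\gamma(0)+\Gamma(u,v)$ can be prescribed arbitrarily. The chain rule gives
$$\partial_1\partial_2\bar\partial_1\bar\partial_2(H\circ\gamma)(0)=N_h(u,v)+|\xi|_h^2. \tag{2.2}$$

If $\gamma$ is required to map into a complex submanifold $X$, then $\xi$ ranges over $\mathrm{II}(u,v)+TX$, where $\mathrm{II}$ is the second fundamental form. Minimizing (2.2) gives the Gauss equation
$$N_{h|_X}(u,v)=N_h(u,v)+|\mathrm{II}(u,v)|_h^2. \tag{2.3}$$

Put $c=n-d$. We treat two cases simultaneously.

- **Case (S):** $c\ge1$ and $d\ge1$. A pair $(u,v)$ is *admissible* if $u$ and $v$ are proportional.
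- **Case (B):** $c\ge d\ge2$. Every pair is *admissible*.

A metric is *negative* if $N(u,v)>0$ for all admissible pairs of nonzero tangent vectors. On a curve the two notions of negativity coincide.

We repeatedly use the following elementary fact.

> **(C)** If $F$ and $G\ge0$ are continuous on a compact space and $F>0$ on $\{G=0\}$, then $F+KG>0$ for all large $K$.

Finally, $\mathbb B_R$ is the open ball of radius $R$ about $0$ in $\mathbb C^n$.

## 3. A jet condition

Let $E=\mathbb C^{c+1}\times\{0\}\subset\mathbb C^n$. Let $P$ be the orthogonal projection onto $E^\perp$, which has dimension $d-1$.

Let $f:U\to\mathbb C^c$ be holomorphic, where $U\subset\mathbb C^n$ is open. An admissible pair of nonzero vectors $(u,v)$ is **bad at $z$** if
$$f(z)=0,\qquad df_z(u)=df_z(v)=0,\qquad d^2f_z(u,v)=0,\qquad |Pu|\,|Pv|=0 .$$
This condition is symmetric in $u$ and $v$, and depends only on the lines they span.

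A **bad curve** is an immersed holomorphic disc $x(t)$ in $U$, together with a nowhere zero holomorphic vector function $w(t)$, such that $(x'(t),w(t))$ is bad at $x(t)$ for every $t$.

Fix $r=4n$. Let $J$ be the space of polynomial maps $\mathbb C^n\to\mathbb C^c$ of degree at most $r$, with a fixed Hermitian norm. Let $j^rf(z)\in J$ be the Taylor polynomial of $f(z+\cdot)$.

**Lemma 3.1.** *There is a closed algebraic subset $A\subset J$ of codimension greater than $n$ with the following property. If $j^rf(z)\notin A$ for all $z\in U$, then $df$ is surjective along $f^{-1}(0)$ and $f$ has no bad curve.*

*Proof.* **Step 1: normal forms.** Let $(x,w)$ be a bad curve. Differentiating $df(w)=0$ and using $d^2f(x',w)=0$ gives $df(w')=0$. Thus
$$x',\,w,\,w'\in\ker df\quad\text{along }x .$$
By the identity theorem, either $x'(t)\in E$ for all $t$ or $w(t)\in E$ for all $t$.

We may pass to a smaller disc with a different centre, reparametrize it, and multiply $w$ by a nowhere zero function. We claim that we then obtain fields $w_1,\dots,w_a\in\ker df$ along $x$, with $x',w_1,\dots,w_a$ linearly independent, of one of the following types. The last column is explained in Step 2.

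| Type | Description | $a$ | $b$ |
|---|---|---|---|
| 1 | $x$ is a straight line | $0$ | $0$ |
| 2 | $x',w_1\in E$ | $1$ | $2c-1$ |
| 3 | $w_1$ is constant | $1$ | $n-1$ |
| 4 | $w_1=w$, $w_2=w'$, and $x'\in E$ or $w\in E$ | $2$ | $n-1+c$ |
| 5 | $x'\in E$ and $w_1'=\alpha x'$ for a function $\alpha$ | $1$ | $c+1$ |

In Case (S) we may take $w=x'\in E$. Either $x$ is a line, or we obtain type 2 with $w_1=x''$. So only types 1 and 2 are used in this case.

In Case (B), if $x',w,w'$ are independent somewhere, we obtain type 4. Suppose they are dependent everywhere. There are three possibilities.

- Suppose $w\in E$ and $w\wedge w'\equiv0$. Rescale $w$ to be constant. We obtain type 1 if $x'\wedge w\equiv0$, and type 3 otherwise.
- Suppose $w\in E$ and $w\wedge w'\not\equiv0$. On a smaller disc, $x'\in\operatorname{span}(w,w')\subset E$. One of $w,w'$ is independent of $x'$, which gives type 2.
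- Suppose $w$ does not lie identically in $E$. Then $x'\in E$. Choose a linear form $\lambda$ vanishing on $E$ and rescale so that $\lambda(w)=1$ on a smaller disc. Then $x'$ and $w$ are independent, so $w'\in\operatorname{span}(x',w)$. Since $\lambda(w')=0$, we have $w'=\alpha x'$. This is type 5 with $w_1=w$.

**Step 2: counting free functions.** In each type, the data $(x-x(0),w_1,\dots,w_a)$ can be described by $b$ free scalar functions, at most $n$ constants, and a finite choice of coordinate indices. This is seen as follows.

Use one coordinate of $x-x(0)$ as the parameter $t$. The curve then requires $n-1$ functions, or $c$ functions if $x'\in E$.

- In type 2, subtract a multiple of $x'$ from $w_1$ to make the parameter coordinate of $w_1$ vanish, and normalize another coordinate to $1$. This leaves $c-1$ functions.
- In type 4, normalize one coordinate of $w$ to $1$. This leaves $n-1$ functions, or $c$ functions if $w\in E$.
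- In type 5, the field $w_1$ is determined by $x$, the function $\alpha$ and the vector $w_1(0)$.
- In types 1 and 3, the constants are the direction of the line and the vector $w_1$, respectively.

In every type that occurs,
$$b<(1+a)c. \tag{3.1}$$
For types 1 and 2 this always holds. For types 3 and 4 it is equivalent to $c\ge d$. For type 5 it is equivalent to $c\ge2$. We also have $b<2n$ in every type.

**Step 3: counting conditions.** The map
$$\Psi(t,y)=x(t)-x(0)+\sum_{i=1}^a y_iw_i(t)$$
is an immersion at $0$, and $f(x(0)+\Psi(t,y))=O(|y|^2)$. Put $F=j^rf(x(0))$. Then the coefficients of $t^j$ and $t^jy_i$ in $F\circ\Psi$ vanish for $0\le j<r$. Pullback of $r$-jets by an immersion is surjective, so these are $(1+a)cr$ independent linear conditions on $F$.

The conditions depend polynomially on the constants and on the Taylor coefficients of order at most $r$ of the free functions. These parameters range over a Zariski open subset of an affine space of dimension at most $b(r+1)+n$. The jets $F$ satisfying the conditions for some value of the parameters therefore form a constructible set of codimension at least
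$$(1+a)cr-b(r+1)-n\ \ge\ r-b-n\ >\ n .$$

Let $A$ be the union of the Zariski closures of these finitely many sets and of the set $\{F:F(0)=0,\ \operatorname{rank}dF_0<c\}$. The last set has codimension $c+(n-c+1)=n+1$. ∎

## 4. Correcting the potential on bad pairs

Let $Z\subset U\times\mathbb P^{n-1}\times\mathbb P^{n-1}$ be the analytic set of triples $(z,[u],[v])$ such that $(u,v)$ is bad at $z$. Let $\pi:Z\to U$ be the projection. We regard $Q\varphi$ as a function on $Z$ by choosing $u$ and $v$ of unit length.

**Lemma 4.1.** *Suppose $f$ has no bad curve. If $\mu$ is a finite positive measure on $Z$ with $\int Q\varphi\,d\mu=0$ for every $\varphi\in C_c^\infty(U,\mathbb R)$, then $\mu=0$.*

*Proof.* Suppose that $\Sigma=\pi(\operatorname{supp}\mu)$ is nonempty. Consider the pairs $(U',W)$ in which $U'\subset U$ is open, $W$ is a connected closed complex submanifold of $U'$, and $\emptyset\ne\Sigma\cap U'\subset W$. Such pairs exist, since we can take $W=U'$ to be a ball.

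Choose a pair with $\dim W$ minimal. After shrinking $U'$ around a point of $\Sigma$, we may assume that $W$ is defined by holomorphic functions $g_1,\dots,g_m$ with independent differentials.

Let $g$ be a linear combination of the $g_i$, and let $0\le\chi\in C_c^\infty(U')$. At points of $W$,
$$Q(\chi|g|^4)(z;u,v)=4\chi(z)\,|dg(u)|^2|dg(v)|^2\ge0 .$$
The hypothesis on $\mu$ therefore implies that $dg(u)\,dg(v)=0$ at every point of $\operatorname{supp}\mu$ over $U'$, for every such $g$. A vector space is not the union of two proper subspaces, so at each such point $u\in T_zW$ or $v\in T_zW$. By the symmetry of $Z$,
$$\Sigma\cap U'\subset Y:=\pi(Z_W),\qquad Z_W=\{(z,[u],[v])\in Z: z\in W,\ u\in T_zW\}.$$

By Remmert's proper mapping theorem, $Y$ is an analytic subset of $W$. Suppose that $Y\neq W$. Put $Y_0=Y$ and $Y_{j+1}=\operatorname{Sing}Y_j$, and take the last $j$ with $\Sigma\cap U'\subset Y_j$. Near a point of $\Sigma\cap U'$ outside $Y_{j+1}$, the set $Y_j$ is a manifold of dimension less than $\dim W$ that contains $\Sigma$. This contradicts minimality. Hence $Y=W$.

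Write $Z_W$ as a countable union of complex manifolds. By Sard's theorem, the projection of one of them to $W$ is a submersion at some point. So $Z_W\to W$ has a local holomorphic section. Lift it to nowhere zero holomorphic vector functions $u(z)$ and $v(z)$, with $u$ tangent to $W$. An integral curve $x(t)$ of $u$, together with $w(t)=v(x(t))$, is a bad curve. This is a contradiction. ∎

**Proposition 4.2.** *Let $\mathcal F$ be a family of holomorphic maps $\mathbb B_3\to\mathbb C^c$ that is compact for locally uniform convergence. Suppose no member has a bad curve in $\mathbb B_2$, and let $\varepsilon>0$. Then there are $K>0$ and a finite set $\mathcal P\subset C_c^\infty(\mathbb B_2,\mathbb R)$ with the following property.*

*For every $f\in\mathcal F$ there is $\varphi\in\mathcal P$ such that*
$$Q\varphi(z;u,v)+K\Big(|Pu|^2|Pv|^2+|d^2f_z(u,v)|^2\Big)\ \ge\ \mathbf 1_{\overline{\mathbb B}_1}(z)-\varepsilon \tag{4.1}$$
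*whenever $|z|\le2$, $f(z)=0$, and $(u,v)$ is an admissible pair of unit vectors in $\ker df_z$.*

*Proof.* Fix a continuous function $\beta\ge0$ with compact support in $\mathbb B_2$ that equals $1$ on $\overline{\mathbb B}_1$. Fix $f\in\mathcal F$, and let $Z'$ be the compact set of its bad triples over $\overline{\mathbb B}_2$.

We claim that some $\varphi\in C_c^\infty(\mathbb B_2,\mathbb R)$ satisfies $Q\varphi-\beta+\varepsilon>0$ on $Z'$. Otherwise $Z'$ is nonempty, and the affine space of all functions $Q\varphi-\beta+\varepsilon$ misses the open cone of strictly positive functions in $C(Z',\mathbb R)$. The Hahn–Banach and Riesz theorems then give a probability measure $\mu$ on $Z'$ with
$$\int(Q\varphi-\beta+\varepsilon)\,d\mu\le0\qquad\text{for all }\varphi .$$
Replacing $\varphi$ by its real multiples shows that $\int Q\varphi\,d\mu=0$ for all $\varphi$, and that $\int\beta\,d\mu\ge\varepsilon$. The restriction of $\mu$ over $\mathbb B_2$ is therefore nonzero, which contradicts Lemma 4.1. This proves the claim.

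The bracket in (4.1) vanishes exactly on bad triples. By (C), for some $K$ the left side of (4.1) is strictly greater than $\beta-\varepsilon$ on the compact set of all the triples $(z,u,v)$ under consideration.

This strict inequality persists, with the same $\varphi$ and $K$, for all members of $\mathcal F$ near $f$. Indeed, triples violating it for a sequence $f_j\to f$ would subconverge to a triple violating it for $f$. Finitely many such neighbourhoods cover $\mathcal F$. Take the corresponding functions $\varphi$ and the largest of the constants $K$. ∎

## 5. Estimated avoidance with universal constants

This section proves the case of Auroux's theorem that we need. The scheme is that of [Do, Au]; compare also [Mo]. We include a proof because **the constants must not depend on the Kähler metric**. Only the threshold for $k$ may depend on it.

Call a constant *universal* if it depends only on $n$, $d$ and the case, (S) or (B). In this section $C$ denotes universal constants.

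**Lemma 5.1.** *Let $\ell=\dim J$. There is a universal $\delta_0\in(0,1/e)$ with the following property. If $f:\mathbb B_3\to\mathbb C^c$ is holomorphic, $|f|\le1$, and $0<\delta\le\delta_0$, then some $q\in J$ with $\|q\|\le\delta$ satisfies*
$$\operatorname{dist}\big(j^r(f+q)(z),A\big)\ge\delta\,(\log\delta^{-1})^{-\ell}\qquad\text{for all }|z|\le2 .$$

*Proof.* By Cauchy's estimates, a Taylor polynomial $g$ of $f$ of order $m$, with $r\le m\le C\log\delta^{-1}$, satisfies $\|j^r(f-g)\|\le\delta^2$ on $\overline{\mathbb B}_2$.

Let $\tau_z:J\to J$ be the translation $q\mapsto q(z+\cdot)$. Consider
$$\Theta:\mathbb C^n\times A\to J,\qquad \Theta(z,\alpha)=\tau_{-z}\big(\alpha-j^rg(z)\big).$$
It is given by polynomials of degree at most $m+r+1$.

Since $\dim(\mathbb C^n\times A)\le\ell-1$, the restrictions to $\mathbb C^n\times A$ of the polynomials of degree at most $t$ span a space of dimension at most $Ct^{\ell-1}$, for $t\ge1$. The polynomials of degree at most $\Delta$ on $J$ form a space of dimension at least $\Delta^\ell/\ell!$. Comparing dimensions, we find an integer $1\le\Delta\le Cm^{\ell-1}$ and a nonzero polynomial $H$ on $J$, of degree at most $\Delta$, with $H\circ\Theta=0$.

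Let $q$ maximize $|H|$ on the ball $\|q\|\le\delta$. The one-variable Bernstein inequality, applied on complex lines through $0$, gives
$$|H(q')|\le(\|q'\|/\delta)^\Delta|H(q)|\qquad\text{for }\|q'\|\ge\delta .$$
Hence $|H-H(q)|\le4|H(q)|$ on the ball of radius $\delta/\Delta$ about $q$. By the Schwarz lemma, $H$ has no zero at distance less than $\delta/(4\Delta)$ from $q$. Therefore, for $|z|\le2$ and $\alpha\in A$,
$$\|j^r(g+q)(z)-\alpha\|=\|\tau_z(q-\Theta(z,\alpha))\|\ge C^{-1}\delta\,(\log\delta^{-1})^{1-\ell}.$$
Subtracting the error $\delta^2$ gives the result when $\delta_0$ is small. ∎

### Charts and nets

Let $\omega\in2\pi c_1(L)$ be a Kähler form on $M$. Give $L$ a Hermitian metric whose local weights $\Phi=-\log|e|^2$ satisfy $i\partial\bar\partial\Phi=\omega$.

Choose a unitary frame at every point $p\in M$. No continuity in $p$ is required. Affine changes of the charts of a finite atlas give charts $\zeta_p:U_p\to\mathbb B_{R_0}$ centred at $p$ that induce these frames. Multiplying local frames of $L$ by exponentials of quadratic polynomials gives holomorphic frames $e_p$ with weights
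$$\Phi_p=|\zeta_p|^2+O(|\zeta_p|^3).$$
All derivatives of these weights and of the coordinate changes are bounded uniformly in $p$. We take $R_0>0$ so small that, on each $U_p$, we have $\Phi_p\ge|\zeta_p|^2/2$ and the $\omega$-distance is within a factor $2$ of the Euclidean distance.

Put $z_p=\sqrt k\,\zeta_p$ and $d_k=\sqrt k\operatorname{dist}_\omega$. For a section $s$ of $(L^k)^{\oplus c}$, define its local expression $s_p$ by
$$s=s_p(z_p)\,e_p^k .$$

Let $\mathcal N_k\subset M$ be a maximal set of points with mutual $d_k$-distances at least $1/2$. For large $k$, maximality and Euclidean packing give the following facts.

- The sets $\{|z_p|\le1\}$, for $p\in\mathcal N_k$, cover $M$, and $\#\mathcal N_k=O(k^n)$.
- A $d_k$-ball of radius $R\le R_1\sqrt k$ contains at most $C(1+R)^{2n}$ points of $\mathcal N_k$. Here $R_1>0$ depends on $\omega$.
- Each point of $M$ lies in at most $\nu$ of the sets $\{|z_p|\le2\}$, $p\in\mathcal N_k$, where $\nu$ is universal.

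**Proposition 5.2.** *There is a universal $\eta>0$ with the following property. For any $(M,L,\omega)$ and any charts as above, and for all sufficiently large $k$, there is a holomorphic section $s$ of $(L^k)^{\oplus c}$ such that, for every $p\in\mathcal N_k$, the map $s_p|_{\mathbb B_3}$ belongs to*
$$\mathcal F_\eta=\big\{f:\mathbb B_3\to\mathbb C^c\text{ holomorphic}:\ |f|\le1,\ \ \operatorname{dist}(j^rf(z),A)\ge\eta\text{ for }|z|\le2\big\}.$$

*Proof.* **Peak sections.** Let $\chi$ be a cutoff function on $\mathbb B_{R_0}$ with values in $[0,1]$, equal to $1$ on $\mathbb B_{R_0/2}$. For $q\in J$, the smooth section $\tilde\sigma_{p,q}=\chi(\zeta_p)\,q(z_p)\,e_p^k$ satisfies
$$|\tilde\sigma_{p,q}|\le C\|q\|(1+|z_p|)^re^{-|z_p|^2/4}\le C\|q\|\,e^{-d_k(p,\cdot)^2/20}.$$

The form $\bar\partial\tilde\sigma_{p,q}$ is supported where $|\zeta_p|\ge R_0/2$, so it is exponentially small in $k$. For large $k$, the bundle $L^k\otimes K_M^{-1}$ has curvature at least $k\omega/2$. Hörmander's $L^2$ estimate [Hö] therefore gives a correction of exponentially small $L^2$ norm that turns $\tilde\sigma_{p,q}$ into a holomorphic section $\sigma_{p,q}$. Interior estimates for $\bar\partial$ on balls of radius $k^{-1/2}$ lose only a power of $k$, so the correction is also exponentially small in the supremum norm.

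Consequently, for large $k$ and all $p,p'$, we have on $\mathbb B_3$
$$|(\sigma_{p,q})_p-q|\le k^{-n-1}\|q\|,\qquad |(\sigma_{p,q})_{p'}|\le\big(Ce^{-d_k(p,p')^2/40}+k^{-n-1}\big)\|q\| .$$

Put $\|f\|_*=\sup_{\mathbb B_3}|f|+\sup_{\overline{\mathbb B}_2}\|j^rf\|$. Summing the last estimates by means of the packing bounds, and applying Cauchy's estimates, we obtain a universal $C_1\ge1$ with the following property.

Fix $D\ge1$ and let $k$ be large. Let $\mathcal N'\subset\mathcal N_k$ have mutual distances at least $D$, and let $t=\sum_{p\in\mathcal N'}\sigma_{p,q_p}$ with all $\|q_p\|\le\delta$. Then
$$\|t_p\|_*\le C_1\delta\quad(p\in\mathcal N_k),\qquad \|t_p-q_p\|_*\le C_1e^{-D^2/80}\delta\quad(p\in\mathcal N'). \tag{5.1}$$
Here the terms $k^{-n-1}$ and the points at distance greater than $R_1\sqrt k$ contribute $o(1)\delta$ in total as $k\to\infty$. They affect only the threshold for $k$.

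**Choice of constants.** Define universal sequences by
$$\delta_1=\min\Big(\delta_0,\frac1{2C_1}\Big),\qquad \eta_i=\delta_i(\log\delta_i^{-1})^{-\ell},\qquad \delta_{i+1}=\frac{\eta_i}{8C_1}.$$
Since $\delta_{i+1}\le\delta_i/2$, we have
$$C_1\sum_i\delta_i\le1,\qquad C_1\sum_{j>i}\delta_j\le\eta_i/4. \tag{5.2}$$
The numbers $\lambda_i=\log\delta_i^{-1}$ satisfy $\lambda_{i+1}\le\lambda_i+C\sqrt{\lambda_i}$. Hence $\lambda_i\le Ci^2$.

For fixed $D$ and large $k$, greedy colouring divides $\mathcal N_k$ into $I=\lceil CD^{2n}\rceil$ classes, each with mutual distances at least $D$. Since $\lambda_I^\ell$ grows at most polynomially in $D$, we can fix a universal $D$ such that
$$C_1e^{-D^2/80}\delta_i\le\eta_i/4\qquad(1\le i\le I). \tag{5.3}$$

**Iteration.** Start with $s^0=0$. Given $s^{i-1}$, apply Lemma 5.1 with $\delta=\delta_i$ to $s^{i-1}_p$, for each $p$ in the $i$-th class. This gives polynomials $q_p$. Put $s^i=s^{i-1}+\sum_p\sigma_{p,q_p}$, the sum being over that class.

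By (5.1) and (5.2), all local expressions at points of $\mathcal N_k$ remain bounded by $1$ on $\mathbb B_3$, so the lemma applies at every stage. For $p$ in the $i$-th class, (5.1) and (5.3) show that $j^rs^i_p$ has distance at least $3\eta_i/4$ from $A$ on $\overline{\mathbb B}_2$. By (5.2), the later stages reduce this distance by at most $\eta_i/4$. Thus $s=s^I$ and $\eta=\eta_I/2$ have the required properties. ∎

## 6. Negativity in $d-1$ ambient directions suffices

**Theorem 6.1.** *There is a universal $\varepsilon_0>0$ with the following property. Let $\omega\in2\pi c_1(L)$ and $h$ be Kähler forms on $M$, and let $\theta:M\to(0,\infty)$ be smooth. Suppose that each $T_xM$ has a subspace $V_x$ of dimension $d-1$, with $\omega$-orthogonal projection $P_x$, such that*
$$N_h(u,v)\ \ge\ \theta(x)\big(|P_xu|_\omega^2\,|P_xv|_\omega^2-\varepsilon_0\big) \tag{6.1}$$
*for all admissible pairs of $\omega$-unit vectors at $x$.*

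*Then for all large $k$ there are a complete intersection $X$ of dimension $d$ and degree $k$, and a Kähler form $h_k$ on $M$ cohomologous to $h$, such that $h_k|_X$ is negative.*

No continuity of $x\mapsto V_x$ is assumed.

*Proof.* The family $\mathcal F_\eta$ is compact by Montel's theorem. By Lemma 3.1, its members have no bad curves in $\mathbb B_2$. Apply Proposition 4.2 to it with $\varepsilon=1/(2\nu)$. The resulting $K$ and $\mathcal P$ are universal. Set
$$\varepsilon_0=\frac1{4K\nu}.$$

Choose the unitary frame at each $p$ so that $V_p$ corresponds to $E^\perp$. Let $s$ be the section given by Proposition 5.2. By Lemma 3.1 it is transverse to zero. Put $X=s^{-1}(0)$.

For each $p\in\mathcal N_k$, let $\varphi_p\in\mathcal P$ be the function associated with $s_p$ by Proposition 4.2. Define
$$\psi_k=\frac1{K\nu k^2}\sum_{p\in\mathcal N_k}\theta(p)\,\varphi_p\circ z_p,\qquad h_k=h+i\partial\bar\partial\psi_k .$$

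In the rest of the proof, implied constants may depend on $M,L,\omega,h,\theta$, but not on $k$, the point or the vectors.

In a fixed atlas, the derivatives of order $j$ of each term of $\psi_k$ are $O(k^{j/2-2})$, and at most $\nu$ supports contain any given point. Thus $h_k-h=O(k^{-1})$, so $h_k$ is Kähler for large $k$. The Christoffel symbols of $h_k$ and $h$ differ by $O(k^{-1/2})$.

Fix $x\in X$ and an admissible pair of $\omega$-unit vectors $u,v\in T_xX$. Let $\mathrm{II}=\mathrm{II}(u,v)$ be the second fundamental form for $h_k$, measured with $h_k$. Let $\mathcal I$ be the set of $p\in\mathcal N_k$ with $|z_p(x)|\le2$.

For $p\in\mathcal I$, the vectors $d\zeta_p(u)$ and $d\zeta_p(v)$ have length $1+O(k^{-1/2})$. Let $u_p$ and $v_p$ be their normalizations. They form an admissible unit pair in the kernel of $ds_p$ at $z_p(x)$. We make three estimates.

*The change in curvature.* A change of holomorphic chart alters $Q$ of a function only by terms involving its derivatives of order at most three. Also $\theta(p)=\theta(x)+O(k^{-1/2})$ for $p\in\mathcal I$. So (2.1) gives
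$$N_{h_k}(u,v)=N_h(u,v)+\frac{\theta(x)}{K\nu}\sum_{p\in\mathcal I}Q\varphi_p(z_p(x);u_p,v_p)+O(k^{-1/2}). \tag{6.2}$$

*The projection term.* Put $T=N_h(u,v)/\theta(x)+\varepsilon_0$. By (6.1), $T\ge0$. Apply (6.1) at the point $p$ to the unit vectors with coordinates $u_p$ and $v_p$. Since $N_h$ and $\theta$ are smooth and $\operatorname{dist}(p,x)=O(k^{-1/2})$, we obtain
$$|Pu_p|^2|Pv_p|^2\le T+O(k^{-1/2}). \tag{6.3}$$

*The Hessian term.* Take a germ $\gamma:(\mathbb C^2,0)\to X$ with first derivatives $u,v$ and with $h_k$-covariant mixed derivative $\mathrm{II}$. Differentiating $s_p(\sqrt k\,\zeta_p\circ\gamma)=0$ gives, in the chart $\zeta_p$,
$$k\,d^2s_p(u,v)+\sqrt k\,ds_p\big(\mathrm{II}-\Gamma_{h_k}(u,v)\big)=0 .$$
Both $ds_p$ on $\overline{\mathbb B}_2$ and $\Gamma_{h_k}$ are bounded. Hence
$$|d^2s_p(u_p,v_p)|^2=O(k^{-1})\,(1+|\mathrm{II}|^2). \tag{6.4}$$

Now sum (4.1) over $p\in\mathcal I$. There are at most $\nu$ terms, and at least one has $|z_p(x)|\le1$. Using (6.3), (6.4) and $T\ge0$, we get
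$$\sum_{p\in\mathcal I}Q\varphi_p(z_p(x);u_p,v_p)\ \ge\ \frac12-K\nu T-O(k^{-1/2})(1+|\mathrm{II}|^2).$$
When this is inserted in (6.2), the term $N_h(u,v)$ cancels. The Gauss equation (2.3) then gives
$$N_{h_k|_X}(u,v)\ \ge\ \theta(x)\,\varepsilon_0+|\mathrm{II}|^2-O(k^{-1/2})(1+|\mathrm{II}|^2).$$
For large $k$ this is positive, uniformly in $x$, $u$ and $v$. ∎

## 7. The induction

We now produce the metrics required by Theorem 6.1. The metric $h$ will be negative along the kernel of the derivative of a section $\sigma$. The metric $\omega$ will stretch the remaining directions very strongly. This is why $\varepsilon_0$ has to be independent of $\omega$.

**Proposition 7.1.** *Let $d\ge2$. Suppose that $M$ contains a complete intersection $S$ of dimension $d-1$ on which some Kähler form of $M$ in $2\pi c_1(L)$ restricts to a negative metric. Then for every $\varepsilon_0>0$ there are Kähler forms $h,\omega\in2\pi c_1(L)$, a function $\theta$ and subspaces $V_x$ as in Theorem 6.1 that satisfy (6.1).*

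*Proof.* Let $S$ be defined by a section $\sigma$ of $(L^m)^{\oplus(n-d+1)}$. Dividing both $h$ and $\omega$ by $m$ preserves (6.1), with $\theta$ replaced by $m\theta$. We may therefore replace $L$ by $L^m$ and assume $m=1$.

Let $\omega_0\in2\pi c_1(L)$ be a Kähler form with $\omega_0|_S$ negative, and give $L$ a metric of curvature $\omega_0$. Unmarked norms and covariant derivatives refer to these metrics. Put $\rho=|\sigma|^2$.

**Step 1: a family of metrics.** For $\Lambda>0$, define a smooth function $g$ by $g(0)=0$ and $g'(\rho)=\int_0^\Lambda e^{-t\rho}\,dt$. Then
$$1-\rho g'=e^{-\Lambda\rho},\qquad g'+\rho g''=\Lambda e^{-\Lambda\rho},\qquad g''\le0. \tag{7.1}$$
On the fibres of $L^{\oplus(n-d+1)}$, define the Hermitian form
$$q_\Lambda(y)=e^{\Lambda\rho}\big(g'(\rho)|y|^2+g''(\rho)|\langle y,\sigma\rangle|^2\big).$$
By (7.1) and the Cauchy–Schwarz inequality, $q_\Lambda(y)\ge\Lambda|y|^2$.

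Put $\omega_\Lambda=\omega_0+i\partial\bar\partial\,g(\rho)$. Since $\partial_v\rho=\langle\nabla_v\sigma,\sigma\rangle$ and $\partial_v\partial_{\bar v}\rho=|\nabla_v\sigma|^2-\rho|v|^2$, we have
$$|v|^2_{\omega_\Lambda}=e^{-\Lambda\rho}\big(|v|^2+q_\Lambda(\nabla_v\sigma)\big). \tag{7.2}$$
So $\omega_\Lambda$ is a Kähler form in $2\pi c_1(L)$ for every $\Lambda>0$.

**Step 2: curvature along $\ker\nabla\sigma$.** We claim that, for large $\Lambda$, we have $N_{\omega_\Lambda}(u,v)>0$ for every $x\in M$ and every admissible pair of unit vectors $u,v\in\ker\nabla\sigma(x)$.

Choose a frame of $L$ near $x$ whose weight $\Phi$ vanishes at $x$, together with its purely holomorphic derivatives of orders one and two. Let $\gamma(t_1,t_2)$ be any holomorphic germ at $x$ with first derivatives $u,v$. Let $\xi$ be its $\omega_0$-covariant mixed derivative. Put
$$y=\nabla^2\sigma(u,v)+\nabla_\xi\sigma,\qquad G=N_{\omega_0}(u,v)+|\xi|^2,$$
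$$\mu=1+|\langle u,v\rangle|^2,\qquad \alpha=\langle y,\sigma(x)\rangle,\qquad \rho_0=\rho(x).$$

We compute Taylor expansions modulo $t_1^2,t_2^2,\bar t_1^2,\bar t_2^2$, and write $\tau=t_1t_2\bar t_1\bar t_2$. In the chosen frame,
$$\sigma\circ\gamma=\sigma(x)+y\,t_1t_2 .$$

Every monomial of $\Psi=\Phi\circ\gamma$ contains both a holomorphic and an antiholomorphic variable. The quadratic part of $\Psi$ is $|t_1u+t_2v|^2$, and by (2.2) its coefficient of $\tau$ is $G$. In particular,
$$\Psi^2=2\mu\tau,\qquad t_1t_2\Psi=\bar t_1\bar t_2\Psi=0 .$$

Hence $\rho\circ\gamma=|\sigma(x)+y\,t_1t_2|^2e^{-\Psi}=\rho_0+R$, where
$$R=2\operatorname{Re}(\alpha t_1t_2)-\rho_0\Psi+(|y|^2+\rho_0\mu)\tau,\qquad R^2=2(|\alpha|^2+\rho_0^2\mu)\tau,\qquad R^3=0 .$$

The function $\Phi+g(\rho)$ is a local potential of $\omega_\Lambda$. The coefficient of $\tau$ in its pullback by $\gamma$ is
$$G+g'(\rho_0)\big(|y|^2+\rho_0\mu-\rho_0G\big)+g''(\rho_0)\big(|\alpha|^2+\rho_0^2\mu\big)=e^{-\Lambda\rho_0}\big(G+\Lambda\rho_0\mu+q_\Lambda(y)\big).$$
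This is at least
$$e^{-\Lambda\rho_0}\big(G+\Lambda(\rho_0+|y|^2)\big). \tag{7.3}$$

The triples $(x,u,v)$ under consideration form a compact set. So $G>0$ whenever $|\xi|$ exceeds a fixed constant. The remaining quadruples $(x,u,v,\xi)$ form a compact set, on which $G$ and $\rho_0+|y|^2$ are continuous and independent of $\Lambda$.

Suppose that $\rho_0+|y|^2=0$. Then $x\in S$ and $u,v\in T_xS$. Germs mapping into $S$ have $y=0$, so
$$\nabla^2\sigma(u,v)+\nabla_{\mathrm{II}_S(u,v)}\sigma=0 .$$
Comparing with the equation $y=0$ for our germ, we get $\xi-\mathrm{II}_S(u,v)\in\ker\nabla\sigma(x)=T_xS$. Therefore
$$G\ge N_{\omega_0}(u,v)+|\mathrm{II}_S(u,v)|^2=N_{\omega_0|_S}(u,v)>0 .$$

By (C), the expression (7.3) is positive for all $(x,u,v,\xi)$ once $\Lambda$ is large. Now choose $\gamma$ with zero $\omega_\Lambda$-covariant mixed derivative. Then (2.2), applied to $\omega_\Lambda$, proves the claim.

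Fix such a value $\Lambda_0$ and put $h=\omega_{\Lambda_0}$. By (C) and homogeneity, there are $\kappa,C_2>0$ such that every admissible pair in $TM$ satisfies
$$N_h(u,v)\ge\kappa|u|^2|v|^2-C_2\big(|\nabla_u\sigma|^2|v|^2+|u|^2|\nabla_v\sigma|^2\big). \tag{7.4}$$

**Step 3: stretching.** Choose $\Lambda\ge2C_2/(\kappa\varepsilon_0)$ and put $\omega=\omega_\Lambda$. The kernel of $\nabla\sigma(x)$ has dimension at least $d-1$. Let $V_x$ be any $(d-1)$-dimensional subspace of it.

By (7.2), we have $\langle v,w\rangle_\omega=e^{-\Lambda\rho}\langle v,w\rangle$ for all $v\in T_xM$ and $w\in V_x$. So the orthogonal projection $P_x$ onto $V_x$ is the same for $\omega$ and for $\omega_0$. For an $\omega$-unit vector $u$, it follows from this and (7.2) that
$$e^{\Lambda\rho}|P_xu|^2_\omega\le|u|^2\le e^{\Lambda\rho},\qquad |\nabla_u\sigma|^2\le e^{\Lambda\rho}/\Lambda .$$
Thus (7.4) gives, for admissible pairs of $\omega$-unit vectors,
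$$N_h(u,v)\ge\kappa e^{2\Lambda\rho}\Big(|P_xu|_\omega^2|P_xv|_\omega^2-\frac{2C_2}{\kappa\Lambda}\Big).$$
This implies (6.1) with $\theta=\kappa e^{2\Lambda\rho}$. ∎

**Proof of Theorem 1.1.** Fix $M$ and $L$, and use induction on $d$.

Let $d=1$. Take any Kähler form $h=\omega\in2\pi c_1(L)$ and $V_x=0$. Then (6.1) holds when $\theta$ is a large constant, so Theorem 6.1 proves (S). For curves, (B) is the same statement.

Let $d\ge2$. In either case the hypothesis on $(n,d)$ implies the hypothesis on $(n,d-1)$. By induction there is a complete intersection $S$ as in Proposition 7.1. Apply that proposition with the universal constant $\varepsilon_0$ of Theorem 6.1. Theorem 6.1 then gives the result for every large $k$. ∎

**Proof of Corollary 1.2.** We use Schneider's theorem [Sc]: if $X\subset\mathbb P^n$ is smooth of dimension $d>n/2$, then $H^0(X,\operatorname{Sym}^m\Omega^1_X)=0$ for all $m\ge1$.

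(1) Apply Theorem 1.1(S) to $(\mathbb P^{d+1},\mathcal O(1))$. The form $h$ is defined on the ambient space. By (2.3), it remains negative on all hypersurfaces close to $X$. Simple connectivity follows from the Lefschetz hyperplane theorem, and the vanishing of symmetric differentials follows from Schneider's theorem.

A Hermitian metric of nonpositive bisectional curvature would make $\Omega^1_X$ nef. Let $Y\subset\mathbb P^3$ be a smooth two-dimensional linear section of $X$. Then $\Omega_Y^1$, being a quotient of $\Omega^1_X|_Y$, would be nef, and so $c_1^2(Y)-c_2(Y)\ge0$. But $c_1^2(Y)-c_2(Y)=k(10-4k)<0$.

(2) Existence for $n\ge2d$ is Theorem 1.1(B). Conversely, negative bisectional curvature makes $\Omega^1_X$ ample, so its large symmetric powers have nonzero sections. Schneider's theorem then forces $n\ge2d$. ∎
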